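\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
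\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\reg}{reg}

\title{Wild monodromy on prime-to-$p$ fundamental groups of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a smooth curve over a Henselian discretely valued field whose residue field is algebraically closed of characteristic $p>0$. For odd $p$, we prove that the outer Galois action on the prime-to-$p$ fundamental group of $U$ is determined by discrete invariants of a semistable reduction: the metric dual graph, the genera, and the ramification filtrations and cotangent characters of the Galois action on the components. No tameness is assumed. For $p=2$ the statement is false, but it holds once the filtrations are replaced by the local actions themselves. The main tool is an extension of Frobenius' character formula to wildly ramified covers, with one local constant for each branch point. It also shows that, for odd $p$, the action of a $p$-group on the prime-to-$p$ fundamental group of a projective curve is determined by its character on $H^1$.
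\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a Henselian discrete valuation ring whose residue field $k$ is algebraically closed of characteristic $p>0$. Let $K$ be its fraction field, with absolute Galois group $G_K$. Let $X$ be a smooth, projective, geometrically connected curve over $K$, let $D\subset X$ be a possibly empty divisor that is \'etale over $K$, and put $U=X\sm D$. Write $\Delta$ for the maximal prime-to-$p$ quotient of $\pi_1(U_{\bar K})$. The fundamental exact sequence of $U$ has a quotient
\begin{equation}\label{eq:fund}
1\to\Delta\to\Pi(U)\to G_K\to1,
\end{equation}
which gives the monodromy action $G_K\to\Out(\Delta)$.

The group $\Delta$ was computed by Grothendieck \cite{SGA1}. For semistable curves, the description of the monodromy by Dehn twists goes back to \cite{Oda,AMO}. Hasson and Yelton \cite{HY} treated the projective line minus rational points. By comparison with a complex family, they showed that the action depends only on the intersection multiplicities of the punctures.

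In general, wild inertia acts through a nontrivial finite group \cite{Kisin}, and there may be no complex family to compare with. Logarithmic geometry still expresses \eqref{eq:fund} in terms of a special fiber with its Galois action. But this leaves open how a wild automorphism group of a curve in characteristic $p$ acts on the fundamental group, and how that action depends on the curve. We show that for odd $p$ only discrete invariants matter, so that the principle of \cite{HY} holds for every curve.

\subsection{Comparison of monodromy actions}

Put $\zz'=\varprojlim_{p\nmid n}\mu_n(k)$, written additively, and let $\varepsilon:G_K\to\zz'$ be the tame character. Choose a Galois-stable semistable model of $(X,D)$ over a finite Galois extension of $K$, in which $D$ extends to disjoint sections of the smooth locus. After subdividing the nodes, we may and do assume that no element of $G_K$ exchanges the two branches of a node.

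Let $X_s$ be the special fiber and let $J$ be the image of $G_K$ in $\Aut(X_s)\times\zz'$. For a component $X_\alpha$ of the normalization of $X_s$, let $J_\alpha$ be its stabilizer and let $G_\alpha$ be the image of $J_\alpha$ in $\Aut(X_\alpha)$. A point of $X_\alpha$ is \emph{special} if it is marked, lies over a node, or has nontrivial stabilizer in $G_\alpha$. The \emph{reduction type} consists of:
\begin{enumerate}
\item[(i)] the group $J$ with the character $\varepsilon$;
\item[(ii)] the $J$-sets of components and of special points, with their incidences, the subset of marked points, and the pairing of points into nodes;
\item[(iii)] the thickness of each node, that is, the valuation of $a$ in a local equation $uu'=a$, where $K^\times$ has value group $\zz$;
\item[(iv)] the genus of each $X_\alpha$ and the kernel of $J_\alpha\to G_\alpha$;
\item[(v)] for each special point of $X_\alpha$, the ramification filtration of its stabilizer in $G_\alpha$ and the character of that stabilizer on the cotangent line.
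\end{enumerate}

\begin{thm}\label{thm:comparison}
The extension \eqref{eq:fund} is the pullback of an extension $\Pi_J$ of $J$ by $\Delta$, with the following properties. Let $U'$ be a second curve, over a field $K'$ with the same residue field, and suppose given an isomorphism between reduction types of $U$ and $U'$.

a) If $p$ is odd, the given isomorphism $J\to J'$ lifts to an isomorphism $\Pi_J\to\Pi_{J'}$. In particular the two monodromy actions are isomorphic.

b) If $p=2$, the same holds provided that, at corresponding special points, the actions of the stabilizers on the complete local rings are isomorphic. Without this proviso it can fail.
\end{thm}

\begin{rmk}
The fields $K$ and $K'$ may have different characteristics. Suppose instead that $K=K'$ and that $J\to J'$ is compatible with the maps from $G_K$. Then the prime-to-$p$ Galois covers of $U_{\bar K}$ and $U'_{\bar K}$ correspond bijectively, and corresponding covers have the same field of moduli. For the projective line minus rational points, the reduction type is a metric tree, and we recover the independence statement of \cite{HY}.
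\end{rmk}

\subsection{Group actions on smooth curves}

Theorem \ref{thm:comparison} comes from a classification that applies to every finite group. Let $G$ act faithfully on a connected smooth projective curve $Y$ over $k$. Choose points $b_1,\dots,b_r$ ($r\ge1$) in distinct orbits, including every orbit that is not free. Removing these orbits, we obtain as in \eqref{eq:fund} an extension $\Pi(Y,b)$ of $G$ by a prime-to-$p$ fundamental group. It comes with maps $\iota_i:\cD_i\to\Pi(Y,b)$, where the local group $\cD_i$ is an extension of the stabilizer of $b_i$ by the tame inertia group $\zz'$.

We say that $(Y,b)$ and $(Y',b')$ have the \emph{same local data} if, for each $i$, the points $b_i$ and $b_i'$ have the same stabilizer, ramification filtration and cotangent character. There is then a unique identification $\cD_i=\cD_i'$ that is the identity on the stabilizer and on $\zz'$. Each central extension of $G$ with prime-to-$p$ kernel gives a \emph{lifting invariant} in the sense of Fried and Serre (cf.\ \cite{SerreLift}); we recall it in \S\ref{sec:class}.

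\begin{thm}\label{thm:class}
Let $p$ be odd, and let $(Y,b)$ and $(Y',b')$ have the same genus and the same local data. The following are equivalent.

a) There is an isomorphism $\Pi(Y,b)\to\Pi(Y',b')$ over $G$ carrying each $\iota_i$ to a conjugate of $\iota_i'$ by an element of the kernel of $\Pi(Y',b')\to G$.

b) The two curves have the same lifting invariants.

Condition (b) is automatic if $G$ has a normal Sylow $p$-subgroup with cyclic quotient. These statements also hold for $p=2$ if $G$ has a normal Sylow $2$-subgroup and the actions on the complete local rings at $b_i$ and $b_i'$ are isomorphic.
\end{thm}

For $p$-groups the answer is explicit. Let $p$ be odd, and let a $p$-group $P$ act faithfully on $Y$, with quotient of genus $g$. Let $\Pi(Y)$ be the resulting extension of $P$ by the prime-to-$p$ fundamental group of the projective curve $Y$. By Artin's induction theorem, the sum $a$ of the induced Artin characters of the branch points is uniquely of the form
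\begin{equation}\label{eq:artin}
a=\sum_C n_Cu_C,\qquad u_C=\Ind_C^P(\reg_C-1),\qquad n_C\in\zz[1/p].
\end{equation}
Here $C$ runs over the conjugacy classes of nontrivial cyclic subgroups. For an action on a Riemann surface, $n_C$ is the number of branch points with inertia group $C$. In characteristic $p$ it can be fractional or negative, which is Bertin's obstruction to lifting \cite{Bertin}.

Let $P$ act on a finite group $N$ of order prime to $p$. A $P$-invariant $\psi\in\Irr(N)$ has a unique extension $\chi_0$ to $N\rtimes P$ whose determinant is trivial on $P$ \cite[Corollary 8.16]{Isaacs}. By uniqueness, $\chi_0$ is fixed by the Galois automorphisms that fix the prime-to-$p$ roots of unity. Its values on $P$ are therefore integers, and they are nonzero because they are congruent to $\psi(1)$ modulo $p$. For $C=\langle\sigma\rangle$ put
\begin{equation}\label{eq:omega}
\omega_\psi(C)=[N:C_N(\sigma)]\,\chi_0(\sigma)/\psi(1)\in\qq^\times .
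\end{equation}

\begin{thm}\label{thm:pgroup}
Let $p$ be odd. The number of homomorphisms $\Pi(Y)\to N\rtimes P$ over $P$ is
\begin{equation}\label{eq:count}
|N|\sum_{\psi\in\Irr(N)^P}\Big(\frac{|N|}{\psi(1)}\Big)^{2g-2}\prod_C\omega_\psi(C)^{n_C},
\end{equation}
where fractional powers denote real roots. If $Y'$ is another projective curve over $k$, or a compact Riemann surface, with a faithful action of $P$, then $\Pi(Y)\cong\Pi(Y')$ over $P$ if and only if $P$ has the same character on $H^1(Y,\qq_\ell)$ and $H^1(Y',\qq_\ell)$ for a prime $\ell\ne p$.
\end{thm}

Thus a wild branch point behaves like a virtual collection of branch points on a Riemann surface.

\begin{rmk}
Prime-to-$p$ covers of a wild cover with \emph{abelian} group are governed by the Grothendieck--Ogg--Shafarevich formula \cite{Raynaud}; see Kumar and Mandal \cite{KM} for the corresponding embedding problems. Actions of cyclic groups lift to characteristic $0$ by work of Obus, Wewers and Pop \cite{OW,Pop}, and so can be studied topologically. In general there is no topological model, since even the representation on $H^1$ can fail to be rational \cite{ESS}. Nor does Theorem \ref{thm:class} follow by deforming one curve into the other, as we make no claim that the relevant moduli spaces are connected. Our theorems concern only the prime-to-$p$ quotient. They determine it through its finite quotients, and do not give generators and relations.
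\end{rmk}

\subsection{Outline of the paper}

In \S\ref{sec:lifts} we state a product formula (Theorem \ref{thm:product}) which counts the lifts of a wild cover. We prove it when the group of the cover has a normal Sylow $p$-subgroup. The idea is to interpolate between the given cover and a tame one, at the price of one extra branch point, whose contribution is nonzero and can be cancelled. In \S\ref{sec:app} we deduce Theorems \ref{thm:class} and \ref{thm:pgroup} and give the example for $p=2$. In \S\ref{sec:proof} we deduce Theorem \ref{thm:comparison} and finish the proof of the product formula, by reduction to cyclic wild inertia. This reduction uses Clifford theory, an induction argument of Dress \cite{Dress}, and the classification of finite simple groups.

\section{Lifts of wildly ramified covers}\label{sec:lifts}

From now on, except in \S\ref{sec:assembly}, the letter $X$ denotes a curve over $k$. A \emph{$p'$-group} is a finite group of order prime to $p$.

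\subsection{Local homomorphisms, specialization and lifts}

Fix a generator of $\zz'$. Let $I$ be the absolute Galois group of $k((u))$, with wild subgroup $I^w$ and upper ramification groups $I^\nu$. Choose $c\in I$ lifting the fixed generator, with $I=I^w\rtimes\overline{\langle c\rangle}$. It is unique up to conjugacy. A \emph{local homomorphism} is a continuous homomorphism $\lambda$ from $I$ to a finite group $E$. Its \emph{type} is the $E$-conjugacy class of the family
\[
\big(\lambda(c),\ (\lambda(I^\nu))_{\nu>0}\big).
\]
The torsor defined by $\lambda$ extends functorially to a torsor on $\Gm$ that is tame at $\infty$ and has monodromy group $\lambda(I)$ \cite{Harbater,Katz}. We call it the \emph{Katz--Gabber extension}. It is unramified at $\infty$ if $\lambda(c)=1$.

We use the following form of the specialization theorem; see \cite[XIII]{SGA1} and \cite{Saidi,Kisin,Stix,Lepage}.

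\begin{thm}\label{thm:sp}
Let $\cY$ be a proper semistable curve with smooth generic fiber over a strictly Henselian discrete valuation ring with residue field $k$, with disjoint marked sections in its smooth locus. Let $N$ be a $p'$-group. An $N$-torsor on the geometric generic fiber minus the marked points is equivalent to the following data:
\begin{itemize}
\item an $N$-torsor on the normalized special fiber, minus the marked points and the branches of the nodes;
\item at each node, an isomorphism between the local torsors at the two branches, both viewed as Kummer covers of the node. This identifies the two tame inertia groups by inversion.
\end{itemize}
The equivalence respects the local torsors at the marked points. It also respects automorphisms of $\cY$, including semilinear ones.
\end{thm}

Torsors under $p'$-groups are also unchanged by extension of the algebraically closed base field.

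Let $E$ be a finite group, $N$ a normal $p'$-subgroup, and $G=E/N$. A \emph{datum} for $(E,N)$ consists of:
\begin{itemize}
\item a connected smooth projective curve $X$ of genus $g$, a finite subset $\Sigma$, and a point $y\notin\Sigma$;
\item a $G$-torsor $Q_0$ on $X^\circ=X\sm(\Sigma\cup\{y\})$, possibly disconnected, that is tame at $y$;
\item for each $x\in\Sigma$, an $E$-torsor over the local field $k((u_x))$ lifting $Q_0$, given by a local homomorphism $\lambda_x$.
\end{itemize}
A \emph{lift} is an $E$-torsor $Q$ on $X^\circ$ lifting $Q_0$, together with isomorphisms to the prescribed local lifts at the points of $\Sigma$.

Take a geometric point of $\Spec k((u_y))$ as base point, so that $c$ gives an element $c_y\in\pi_1(X^\circ)$, and fix a point of $Q_0$ above it. A lift is \emph{pointed} if a point of $Q$ above that one is chosen. Concretely, $Q_0$ gives a homomorphism $\varphi_0:\pi_1(X^\circ)\to G$ and elements $\bar e_x\in G$. The pointed lifts are the tuples $(\varphi,(e_x)_{x\in\Sigma})$ in $E$ lifting these, with
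\[
\varphi|_{I_x}=e_x\lambda_xe_x^{-1}.
\]
They are finite in number and tame at $y$. Write $c_Q=\varphi(c_y)$, and define
\[
s=\sum_{Q\text{ pointed}}c_Q\ \in\ \zz[E].
\]
This element commutes with $N$.

We apply Theorem \ref{thm:sp} to lifts by viewing them as equivariant $N$-torsors on the curve defined by $Q_0$. For $\psi\in\Irr(N)$, let $e_\psi\in\cc[N]$ be the corresponding central idempotent.

\begin{lemma}\label{lem:move}
Let $z\in X^\circ$, and let $\tilde z$ be a point above $z$ in the component of $Q_0$ containing the base point. For a conjugacy class $\cK$ of $N$, let $s(\tilde z,\cK)$ be the sum of $c_Q$ over the pointed lifts on $X^\circ\sm\{z\}$ whose monodromy at $\tilde z$ lies in $\cK$. Then
\[
s(\tilde z,\cK)=s\sum_{n\in\cK}n^{-1}.
\]
Moreover, $se_\psi=0$ unless the image of $\varphi_0$ fixes $\psi$.
\end{lemma}

\begin{proof}
By the smooth case of Theorem \ref{thm:sp}, the left side does not change as $\tilde z$ moves in its component. Let $z$ tend to $y$. The limit is $X$ with a projective line attached at $y$. On that line, $Q_0$ is a Kummer cover and the three local monodromies of a lift satisfy the usual relation. So a pointed lift of the limit is a pointed lift $Q$ of the original datum together with an element $n\in N$, the monodromy at $\tilde z$. Its monodromy at $y$ is $c_Qn^{-1}$. This proves the formula.

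If $\gamma$ lies in the image of $\varphi_0$, then $\gamma\tilde z$ lies in the same component as $\tilde z$, and $s(\gamma\tilde z,\gamma\cK)=s(\tilde z,\cK)$. By linearity $se_\psi=se_{\gamma\psi}$. Multiplying by $e_\psi$ gives the last claim.
\end{proof}

\subsection{Description of the lifts}

A \emph{triple} $(E,N,\rho)$ is a pair as above together with a representation $\rho:E\to\GL(V)$ over $\cc$ whose restriction to $N$ is irreducible. Let $\chi$ be its character, and put
\[
\psi=\chi|_N,\qquad\delta=|N|/\chi(1).
\]
For every datum, $\rho(s)$ is a scalar by Schur's lemma. It does not depend on the choice of base points.

Given $\lambda:I\to E$, consider the datum with $X=\proj^1$, $\Sigma=\{0\}$, $y=\infty$ and $\lambda_0=\lambda$, in which $Q_0$ is the Katz--Gabber extension of $\lambda$ modulo $N$. Let $s_\lambda$ be its element $s$. The \emph{local constant} of $\lambda$ is the scalar
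\[
\kappa(\lambda)=\rho(s_\lambda).
\]
It is invariant under conjugation of $\lambda$. If $\lambda$ is tame, then $s_\lambda=\sum_{n\in N}n\lambda(c)^{-1}n^{-1}$, so
\begin{equation}\label{eq:tame}
\kappa(\lambda)=|N|\,\overline{\chi(\lambda(c))}/\chi(1).
\end{equation}

\begin{thm}[Product formula]\label{thm:product}
Let $(E,N,\rho)$ be a triple.

a) If $p$ is odd, or if $E/N$ has a normal Sylow $p$-subgroup, then every datum satisfies
\begin{equation}\label{eq:product}
\rho(s)=\delta^{2g}\prod_{x\in\Sigma}\kappa(\lambda_x).
\end{equation}

b) If $p$ is odd, then $\kappa(\lambda)$ depends only on the type of $\lambda$.

c) If $p$ is odd and $\lambda(c)=1$, put $P=\lambda(I)$ and write the Artin character of $\lambda$ as in \eqref{eq:artin}. Then
\[
\kappa(\lambda)=|C_N(P)|\prod_C\omega_\psi(C)^{n_C}.
\]
\end{thm}

We recall the classical computation behind \eqref{eq:product}. For $a,b\in E$, Schur's lemma gives
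\begin{equation}\label{eq:schur}
\sum_{e\in bN}|\chi(e)|^2=|N|,\qquad\sum_{a'\in aN,\ b'\in bN}\rho([a',b'])=\delta^2 .
\end{equation}
Suppose that the image of $\varphi_0$ is a $p'$-group. Then so is the image of every $\varphi$. Grothendieck's presentation expresses $c_y$ as a product of $g$ commutators and the inverses of the local generators $c_x$, and there is no other relation. For $x\in\Sigma$, let $w_x=\sum w_x(e)e\in\cc[E]$ commute with $N$ and be supported on the coset $\varphi_0(c_x)^{-1}$. Summing over all lifts $\varphi$ of $\varphi_0$, we get Frobenius' formula
\begin{equation}\label{eq:frob}
\sum_\varphi\rho(\varphi(c_y))\prod_{x\in\Sigma}w_x(\varphi(c_x)^{-1})=\delta^{2g}\prod_{x\in\Sigma}\rho(w_x).
\end{equation}
The same computation applies to an arbitrary finite cover in characteristic $0$.

\subsection{Proof of Theorem \ref{thm:product}(a) for a normal Sylow subgroup}\label{sec:normal}

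In this subsection $p$ is arbitrary. We first prove two lemmas.

\begin{lemma}\label{lem:unit}
If $\lambda(c)=1$, then $\kappa(\lambda)\ne0$.
\end{lemma}

\begin{proof}
Put $P=\lambda(I)$ and $q=|P|$. Let $Y\to\proj^1$ be the connected Katz--Gabber cover with group $P$, and let $h$ be its genus. By the Schur--Zassenhaus theorem, a lift $\varphi$ is locally $N$-conjugate to $\lambda$ exactly when the induced $N$-cover of $Y$ is unramified above $0$. Hence
\[
\kappa(\lambda)=\frac{|C_N(P)|}{\psi(1)}\sum_\varphi\psi(\varphi(c_y)),
\]
where the sum is over these $\varphi$.

Remove the $q$ points of $Y$ above $\infty$. Let $\Omega$ be the set of $N$-torsors on the resulting curve, trivialized at the $q$ points above the base point. Give an element of $\Omega$ the weight $\prod_{i=1}^q\psi(c_i)$, where the $c_i$ are its local monodromies. By Frobenius' formula on $Y$, the total weight is $|N|^q\delta^{2h+q-2}$. This is prime to $p$.

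The group $P$ acts on $\Omega$, and it preserves weights because it fixes $\psi$. The elements of $\Omega$ have no automorphisms, so the fixed points are precisely the $\varphi$ above. Their weights are $\psi(\varphi(c_y))^q$. Therefore
\[
|N|^q\delta^{2h+q-2}\equiv\sum_\varphi\psi(\varphi(c_y))^q\equiv\Big(\sum_\varphi\psi(\varphi(c_y))\Big)^q\pmod p
\]
in the ring of algebraic integers. The last sum is thus nonzero.
\end{proof}

Call a torsor over $k[[t]]((u))$ \emph{constant} if it comes from $k((u))$ after a change of parameter.

\begin{lemma}\label{lem:bubble}
Let $\cQ$ be a $G$-torsor on $X^\circ\times\Spec k[[t]]$, and let $B\subset\Sigma$. Assume that $\cQ$ is constant at the points of $\Sigma\sm B$, and constant and tame at $y$. For $x\in B$, assume that:
\begin{itemize}
\item the special fiber of $\cQ$ is tame at $x$;
\item the restriction of $\cQ$ to $k[[t]]((u_x))$ extends to a torsor $\cQ_x$ on $\Gm\times\Spec k[[t]]$, constant and tame at $\infty$, whose geometric generic fiber is a Katz--Gabber extension.
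\end{itemize}
Choose local lifts $\lambda_x$ on the geometric generic fiber, constant for $x\notin B$. Then its element $s$ is the sum of $c_Q$ over the pointed lifts $Q$ of the special fiber, with local conditions only at $\Sigma\sm B$, weighted by
\[
\prod_{x\in B}w_x(\varphi(c_x)^{-1}).
\]
Here $w_x$ is a conjugate of $s_{\lambda_x}$.
\end{lemma}

\begin{proof}
After a finite extension of $k[[t]]$, let $\cY$ be the normalization of $X\times\Spec k[[t]]$ in $\cQ$, marked at the points over $\Sigma\cup\{y\}$. It is a smooth marked curve except over the closed points $x\in B$. Blow up equivariantly over those points to obtain a semistable marked model. We may arrange that its special fiber is the union of the smooth curve defined by the special fiber of $\cQ$ and nodal curves $T_x$, for $x\in B$. Each $T_x$ is attached at the points over $x$ and carries the corresponding marked points.

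The completion of $\cY$ over $x$ is determined by the restriction of $\cQ$ to $k[[t]]((u_x))$. So the same blow-ups give a semistable model for $\cQ_x$, containing $T_x$ with the same formal neighborhood.

By Theorem \ref{thm:sp}, a lift of the generic fiber of $\cQ$ is obtained by gluing a lift of its special fiber to equivariant data on the $T_x$. The gluing takes place at nodes with tame stabilizer. Now apply the same theorem to $\cQ_x$. Its special fiber is a Kummer cover of $\Gm$, so a pointed lift of that fiber is determined by its monodromy $e$ at $0$, and has monodromy $e^{-1}$ at $\infty$. Hence the number of data on $T_x$, pointed at the node, that glue to monodromy $e$ is the coefficient of $e^{-1}$ in $s_{\lambda_x}$. Changing the point of the $G$-torsor over the node conjugates $s_{\lambda_x}$. The lemma follows.
\end{proof}

Now let $G=P\rtimes G_0$, with $P$ the Sylow $p$-subgroup, and fix a datum. Let $Q_0^{\mathrm{tm}}$ be the torsor obtained from $Q_0$ through the map $G\to G_0\to G$. We construct a family over $\aff^1=\Spec k[t]$ that joins $Q_0^{\mathrm{tm}}$ to $Q_0$.

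\subsubsection*{Local families}
Put $m=|G_0|$. For $x\in\Sigma\cup\{y\}$, pull back the Katz--Gabber extension of $Q_0$ at $x$ along $u=v^m$. It becomes a $\mu_m$-equivariant torsor on $\Spec k[1/v]$ whose quotient by $P$ is trivial. Pull this back along $1/v\mapsto t/v$ and descend. We get a $G$-torsor $\cQ_x$ on $\Gm\times\aff^1$ whose quotient by $P$ is independent of $t$.

For $t\ne0$, the torsor $\cQ_x$ is the Katz--Gabber extension rescaled by $u\mapsto u/t^m$. For $t=0$ it is tame. By Schur--Zassenhaus, this tame fiber is isomorphic over $k((u_x))$ to $Q_0^{\mathrm{tm}}$, as a lift of $Q_0/P$. We fix such isomorphisms.

\begin{lemma}\label{lem:interp}
Let $z\in X^\circ$. There is a $G$-torsor $\cQ$ on $(X^\circ\sm\{z\})\times\aff^1$ with the following properties. Its quotient by $P$ is the pullback of $Q_0/P$. Its fibers at $t=0$ and $t=1$ are $Q_0^{\mathrm{tm}}$ and $Q_0$. Its restriction to $k[t]((u_x))$ is that of $\cQ_x$, for each $x\in\Sigma\cup\{y\}$. These identifications are compatible where they overlap.
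\end{lemma}

\begin{proof}
Let $Z\subset P$ be an elementary abelian subgroup, central in $P$ and normal in $G$. By induction we may assume that $\cQ/Z$ has been constructed. The twist $\mathcal Z$ of $Z$ by this torsor is pulled back from $X^\circ\sm\{z\}$, since $P$ acts trivially on $Z$. Put
\[
M=H^0(X^\circ\sm\{z\},\mathcal Z\otimes_{\ff_p}\mathcal O),
\]
with Frobenius $F$. On the affine schemes under consideration, the cohomology of $\mathcal Z$ is computed by the two-term complex $F-1$. In particular $H^2$ vanishes, so $\cQ/Z$ lifts to some $G$-torsor.

The prescribed torsors differ from this lift by $\mathcal Z$-torsors. These are given by elements $a_0,a_1\in M$ and $a_x\in M\otimes k[t]((u_x))$. The compatibilities are given by elements $b_{x,i}$ with
\[
a_x|_{t=i}-a_i=(F-1)b_{x,i}\qquad(i=0,1).
\]
Subtracting $(F-1)((1-t)b_{x,0}+tb_{x,1})$ from $a_x$, we may assume that $b_{x,i}=0$. Then $a_x-(1-t)a_0-ta_1$ is divisible by $t(t-1)$.

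Since $X\sm\{z\}$ is affine, $M$ is dense in $\prod_xM\otimes k((u_x))$. We can therefore find $a\in M[t]$ with $a|_{t=i}=a_i$, such that each $a-a_x$ is divisible by $t(t-1)$ and is as small as we like in the $u_x$-adic topology. The series $b_x=-\sum_{j\ge0}F^j(a-a_x)$ then converges. It vanishes at $t=0,1$ and satisfies $(F-1)b_x=a-a_x$. Twisting our lift by $a$ gives the required torsor.
\end{proof}

\begin{proof}[Proof of \eqref{eq:product} when $P$ is normal]
Let $\cQ$ be as in Lemma \ref{lem:interp}. Since $Q_0/P$ is unramified at $z$, the restriction of $\cQ$ to $k[t]((u_z))$ comes from a $P$-torsor. The operator $F-1$ is bijective on $u_zk[t][[u_z]]$. By induction on $|P|$, it follows that $P$-torsors over $k[t]((u_z))$ and over $k[t][1/u_z]$ are equivalent. This gives an extension $\cQ_z$ as in Lemma \ref{lem:bubble}. Its fibers at $t=0$ and $t=1$ are trivial.

Consider the geometric generic fiber of $\cQ$ as a datum, with $\Sigma\cup\{z\}$ in place of $\Sigma$. At $x\in\Sigma$, prescribe the rescaling of $\lambda_x$, whose local constant is still $\kappa(\lambda_x)$. At $z$, prescribe a lift $\lambda_z$ whose image is a $p$-group. Let $s'$ be the resulting element of $\zz[E]$. We compute $\rho(s')$ in two ways.

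At $t=1$ the rescaling is a change of parameter. Lemma \ref{lem:bubble} with $B=\{z\}$, followed by Lemma \ref{lem:move}, gives
\[
\rho(s')=\rho(s)\,\kappa(\lambda_z).
\]
At $t=0$ the monodromy group of the special fiber is a $p'$-group. Lemma \ref{lem:bubble} with $B=\Sigma\cup\{z\}$, followed by \eqref{eq:frob}, gives
\[
\rho(s')=\delta^{2g}\,\kappa(\lambda_z)\prod_{x\in\Sigma}\kappa(\lambda_x).
\]
By Lemma \ref{lem:unit} we may cancel $\kappa(\lambda_z)$.
\end{proof}

\section{Applications and examples}\label{sec:app}

In this section we assume Theorem \ref{thm:product}, whose proof is completed in \S\S\ref{sec:ops}--\ref{sec:explicit}. We need a standard fact.

\begin{lemma}\label{lem:extend}
Let $N$ be a normal $p'$-subgroup of $E$, and let $\psi\in\Irr(N)$ be $E$-invariant. There is a central extension $\hat G$ of $G=E/N$, with kernel a $p'$-group, such that $\psi$ extends to $\hat E=E\times_G\hat G$.
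\end{lemma}

\begin{proof}
Let $\rho$ afford $\psi$. Let $\hat E$ be the group of pairs $(e,T)$ such that $T\rho(n)T^{-1}=\rho(ene^{-1})$ for all $n\in N$ and $(\det T)^{|N|}=1$. Embed $N$ by $n\mapsto(n,\rho(n))$, and take $\hat G=\hat E/N$.
\end{proof}

\subsection{Classification of group actions}\label{sec:class}

Let $(Y,b)$ be as in the introduction. Put $X=Y/G$, let $\Sigma$ be the image of the $b_i$, and choose $y\notin\Sigma$. The local homomorphism $\bar\lambda_i:I\to G$ at $b_i$ factors through
\[
\cD_i=I/(I^w\cap\ker\bar\lambda_i).
\]
Suppose that $(Y',b')$ has the same local data. Then, for any homomorphism $\cD_i\to E$ lifting the map to $G$, the two resulting local homomorphisms $I\to E$ have the same type.

Let $\hat G\to G$ be a central extension whose kernel $A$ is a $p'$-group, and choose lifts $\cD_i\to\hat G$. The obstruction to lifting the cover to $\hat G$ with these local conditions lies in $H^2_c(X\sm\Sigma,A)\cong A$. This is the \emph{lifting invariant}. Equivalently, such a lift exists on $X^\circ$, and the invariant is its monodromy at $y$.

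\begin{proof}[Proof of Theorem \ref{thm:class}]
An isomorphism as in (a) preserves the vanishing of lifting invariants. Changing the lift $\cD_1\to\hat G$ translates both invariants by the same, arbitrary, element of $A$. So (a) implies (b).

If $G$ has a normal Sylow $p$-subgroup with cyclic quotient, then the quotient of $\hat G$ by its normal Sylow $p$-subgroup is abelian. In that quotient, the invariant is the inverse of the product of the images of the tame generators. So it depends only on the local data.

Now assume (b). The quotients $Y/G$ and $Y'/G$ have the same genus $g$, by the Riemann--Hurwitz formula. Let $E\to G$ be a surjection whose kernel $N$ is a $p'$-group, and choose lifts $\Lambda_i:\cD_i\to E$. Let $h(E,\Lambda)$ be the number of homomorphisms $\varphi:\Pi(Y,b)\to E$ over $G$ such that each $\varphi\iota_i$ is $N$-conjugate to $\Lambda_i$. We claim that this number is the same for $Y'$.

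Form the element $s\in\zz[N]$ of the corresponding datum, and let $s(\psi)$ be the scalar by which it acts in $\psi\in\Irr(N)$. Taking the coefficient of $1$ in $s$ gives
\begin{equation}\label{eq:h}
h(E,\Lambda)\prod_i|C_N(\Lambda_i)|=\frac1{|N|}\sum_\psi\psi(1)^2s(\psi).
\end{equation}
Since $Y$ is connected, Lemma \ref{lem:move} shows that only $E$-invariant $\psi$ contribute.

For such a $\psi$, take $\hat E$ as in Lemma \ref{lem:extend}, with $\rho$ extending $\psi$, and lift each $\Lambda_i$ to $\hat E$. Let $\hat\lambda_i$ be the resulting local homomorphisms. Lift the cover $Y\to X$ to a $\hat G$-torsor on $X^\circ$ with the induced local conditions. Its monodromy at $y$ is the lifting invariant $a$. Lifts of this torsor to $\hat E$ are the same as lifts of $Y\to X$ to $E$, and the monodromy at $y$ is multiplied by $a$. Theorem \ref{thm:product}(a) therefore gives
\[
s(\psi)\,\rho(a)=\delta^{2g}\prod_i\kappa(\hat\lambda_i).
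\]
By Theorem \ref{thm:product}(b), the right side is the same for $Y'$. This proves the claim for odd $p$. Under the hypotheses for $p=2$, the group $\hat G$ has a normal Sylow subgroup and the $\hat\lambda_i$ are equal for the two curves, so part (a) suffices.

Sort the homomorphisms $\varphi$ by their image and by the conjugacy classes of the $\varphi\iota_i$ in that image. Induction on $|E|$ shows that the numbers of \emph{surjective} $\varphi$ also agree. Apply this to the finite quotients of $\Pi(Y',b')$ over $G$, with their own local maps, and pass to the inverse limit. We obtain a surjection $\Pi(Y,b)\to\Pi(Y',b')$ with the properties in (a). By symmetry there is a surjection in the other direction. Finitely generated profinite groups are Hopfian, so both are isomorphisms.
\end{proof}

\subsection{Actions of $p$-groups}

\begin{proof}[Proof of Theorem \ref{thm:pgroup}]
By Schur--Zassenhaus, the homomorphisms to be counted are the lifts that are locally $N$-conjugate to the given local homomorphisms into $P\subset N\rtimes P$. Every invariant $\psi$ extends to $N\rtimes P$. So \eqref{eq:count} follows from \eqref{eq:h} and Theorem \ref{thm:product}(a),(c). For a Riemann surface it follows from \eqref{eq:frob}.

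The character of $P$ on $H^1(Y,\qq_\ell)$ is $2+(2g-2)\reg_P+a$ \cite[VI, \S4]{Serre}. It thus determines $g$ and the $n_C$. Every extension of $P$ by a $p'$-group splits. Hence, if the characters agree, the groups $\Pi(Y)$ and $\Pi(Y')$ have equally many homomorphisms over $P$ to each such extension. They are then isomorphic by the argument above. The converse is clear.
\end{proof}

\begin{ex}
Let $P=\ff_{p^2}$ act by translation on the curve $y^{p^2}-y=x^m$, where $p\nmid m$. Then $a=(m+1)(\reg_P-1)$. Hence $n_C=(m+1)/p$ for each of the $p+1$ subgroups of order $p$. If $p\nmid m+1$, no action on a Riemann surface has this character. Formula \eqref{eq:count} nevertheless counts the equivariant covers as though there were $(m+1)/p$ branch points of each kind.
\end{ex}

\subsection{An example in characteristic $2$}\label{sec:two}

Let $p=2$. The quaternion group $Q_8$ acts on the elliptic curve $Y_0:y^2+y=x^3$, fixing the origin and acting freely elsewhere. Thus $Y_0\to\proj^1$ is the Katz--Gabber extension of a surjection $\lambda:I\to Q_8$. Its ramification groups are $Q_8$, the center, and $1$.

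Put $W=Y_0[3]$. Then $Q_8\subset\SL(W)$ is absolutely irreducible and normal in $\GL(W)$. Choose $\gamma\in\GL(W)$ of determinant $-1$, and put $\lambda'=\gamma\lambda\gamma^{-1}$. It has the same type as $\lambda$. By \cite{Harbater}, there are $Q_8$-covers $Y$ and $Y'$ of $\proj^1$ with two branch points, whose local homomorphisms are $(\lambda,\lambda)$ and $(\lambda,\lambda')$. Both have genus $9$.

Let $N$ be the Heisenberg group of order $27$ on $W$. The group $\GL(W)$ acts on $N$, and it acts on the center through the determinant. The $Q_8$-invariant irreducible characters of $N$ are the trivial one and two conjugate characters $\psi,\bar\psi$ of degree $3$. The element $\gamma$ exchanges the last two.

For $\psi$, put $f(\lambda)=\kappa(\lambda)/|C_N(Q_8)|$. As in Lemma \ref{lem:unit}, we have $f(\lambda)=\frac13\sum_\varphi\psi(\varphi(c_y))$. Only central values of $\varphi(c_y)$ contribute. The corresponding $\varphi$ are in bijection with the lifts to $W\rtimes Q_8$ that are unramified over $Y_0$. There are nine of these for each equivariant map $j\in\End_{Q_8}(W)=\ff_3$.

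For such a $\varphi$, the eight points of $Y_0$ over $\infty$ all have the monodromy $\varphi(c_y)$. The relation in the fundamental group of the punctured torus then gives $\varphi(c_y)=\zeta^{j^2}$, for a fixed generator $\zeta$ of the center of $N$. Hence
\[
f(\lambda)=9\big(1+2e^{\pm2\pi i/3}\big)=\pm9\sqrt{-3},\qquad f(\lambda')=\overline{f(\lambda)}=-f(\lambda).
\]

Now count the homomorphisms to $N\rtimes Q_8$ over $Q_8$, using \eqref{eq:h} and \S\ref{sec:normal}. The trivial character contributes the same amount for both curves. The characters $\psi$ and $\bar\psi$ together contribute $-6|N|$ for $Y$ and $+6|N|$ for $Y'$. So $\Pi(Y)$ and $\Pi(Y')$ are not isomorphic over $Q_8$.

The geometric fundamental groups have trivial center \cite{Anderson}, so the two outer actions of $Q_8$ are not isomorphic either. Finally, twist $Y$ and $Y'$ by a surjection $G_K\to Q_8$, where $K=k((t))$. We obtain two curves over $K$ with the same reduction type and non-isomorphic monodromy actions. This proves the last assertion of Theorem \ref{thm:comparison}(b).

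\section{Proof of the comparison theorem}\label{sec:proof}

\subsection{Reduction to the product formula}\label{sec:assembly}

We deduce Theorem \ref{thm:comparison} from Theorem \ref{thm:class}, using the notation of the introduction.

Remove from $X_\alpha$ the marked points and the points over nodes. The action of $G_\alpha$ gives an extension of $G_\alpha$ by the prime-to-$p$ fundamental group $\Delta_\alpha$ of the resulting curve. Let $\Pi_\alpha$ be its pullback to $J_\alpha$. For a branch $b\in X_\alpha$ of a node, let $\Pi_b$ be the pullback of $\cD_b$ to the stabilizer $J_b$. The map $\Pi_b\to\Pi_\alpha$ is well defined up to $\Delta_\alpha$-conjugacy.

There is a unique homomorphism $\tau_b:\cD_b\to\zz'\otimes\qq$ that is the identity on the subgroup $\zz'$. It embeds $\Pi_b$ in $J_b\times(\zz'\otimes\qq)$. The image is determined by the cotangent character.

Consider a node with branches $b,b'$, local equation $uu'=a$ and thickness $\theta$. Pulled back to $G_K$, both $\Pi_b$ and $\Pi_{b'}$ are the group of automorphisms of the universal prime-to-$p$ Kummer cover of the node that lift the Galois action. On the open subgroup fixing $u$, $u'$ and $a$, the maps $\tau_b$, $\tau_{b'}$ and $\theta\varepsilon$ are the Kummer characters of $u$, $u'$ and $a$. Therefore
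\begin{equation}\label{eq:glue}
\tau_b+\tau_{b'}=\theta\varepsilon .
\end{equation}
This holds on the whole group, because $\zz'\otimes\qq$ is torsion-free. So the gluing isomorphism $\Pi_b\cong\Pi_{b'}$ is defined over $J_b$, and it is determined by the reduction type.

These groups and maps form a graph of groups over $J$, on the quotient of the dual graph by $J$. Its profinite fundamental group surjects onto $J$. Let $\Pi_J$ be obtained by replacing the kernel with its maximal prime-to-$p$ quotient. By the equivariance in Theorem \ref{thm:sp}, the pullback of $\Pi_J$ to $G_K$ is $\Pi(U)$.

Now take two curves with the same reduction type. Each $G_\alpha$ is a finite quotient of an open subgroup of $G_K$. It therefore has a normal Sylow $p$-subgroup with cyclic quotient. For one $\alpha$ in each $J$-orbit, apply Theorem \ref{thm:class} to $X_\alpha$ and $X'_\alpha$ with their special points, adding a free orbit if there are none. Then kill the geometric inertia at those removed points that are neither marked nor over nodes.

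We obtain isomorphisms $\Pi_\alpha\cong\Pi'_\alpha$ over $J_\alpha$ that respect the maps from the $\Pi_b$ up to $\Delta_\alpha$-conjugacy. By \eqref{eq:glue} they define an isomorphism of graphs of groups over $J$. Together with \S\ref{sec:two}, this proves Theorem \ref{thm:comparison}.

\subsection{Reduction steps for triples}\label{sec:ops}

It remains to prove Theorem \ref{thm:product}, and we assume from now on that $p$ is odd. Call a triple \emph{good} if it satisfies parts (a) and (b).

To show that a triple is good, it is enough to prove \eqref{eq:product} with \emph{some} function of $(\lambda(c),(\lambda(I^\nu))_\nu)$ in place of $\kappa$. Indeed, applying that formula to the Katz--Gabber datum shows that the function equals $\kappa$.

\begin{lemma}\label{lem:types}
Let $\hat E\to E$ be a surjection whose kernel is a $p'$-group. Every local homomorphism $\lambda$ into $E$ has a lift $\hat\lambda$. If $\lambda'$ has the same type as $\lambda$, then it has a lift of the same type as $\hat\lambda$.
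\end{lemma}

\begin{proof}
Lifts exist because $I$ is a projective profinite group. After conjugation, we may assume that $\lambda'(c)=\lambda(c)$ and $\lambda'(I^\nu)=\lambda(I^\nu)$ for all $\nu>0$. Lift $\lambda'|_{I^w}$ through the isomorphism $\hat\lambda(I^w)\to\lambda(I^w)$, and send $c$ to $\hat\lambda(c)$.
\end{proof}

\begin{lemma}\label{lem:ops}
a) Let $f:E'\to E$ map a normal subgroup $N'$ isomorphically onto $N$. If $(E,N,\rho)$ is good, so is $(E',N',\rho f)$.

b) Twisting $\rho$ by a one-dimensional character of $E$ preserves goodness.

c) If $N$ is abelian, the triple is good, and $\kappa(\lambda)=|N|\Sw_\lambda(N)\,\rho(\lambda(c))^{-1}$, where
\[
\log\Sw_\lambda(N)=\int_0^\infty\log[N:C_N(\lambda(I^\nu))]\,d\nu .
\]

d) Let $M\subset N$ be normal in $E$, and let $\rho=\rho_1\otimes\rho_2$, where $(E,M,\rho_1)$ and $(E/M,N/M,\rho_2)$ are good triples. Then $(E,N,\rho)$ is good, and $\kappa=\kappa_1\kappa_2$. In particular, a triple with $N$ solvable and $\dim\rho=1$ is good.

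e) Let $M\subset N\cap\ker\rho$ be abelian and normal in $E$. Then $(E,N,\rho)$ is good if and only if $(E/M,N/M,\rho)$ is.
\end{lemma}

\begin{proof}
(a) We have $E'=E\times_{E/N}E'/N'$. So a datum for $E'$ and the induced datum for $E$ have the same lifts.

(b) For a character $\eta$ of $E$ and any lift $Q$, we have $\eta(c_Q)\prod_x\eta(\lambda_x(c))=1$. This is the usual relation among the tame generators, applied to the prime-to-$p$ part of $\eta$.

(c) By the relation in (b), we need only count the pointed lifts. Let $\mathcal N$ be the twist of $N$ by $Q_0$, and let $j:X^\circ\to X\sm\{y\}$ be the inclusion. The obstruction to the existence of a lift lies in $H^2(X\sm\{y\},j_!\mathcal N)$. This group vanishes because the curve is affine. The lifts are then classified by $H^1$, with automorphism group $H^0$. By the Grothendieck--Ogg--Shafarevich formula \cite{Raynaud}, the number of pointed lifts is
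\[
|N|\,\frac{|H^1|}{|H^0|}=|N|^{2g}\prod_{x\in\Sigma}|N|\Sw_{\lambda_x}(N).
\]

(d) Group the pointed lifts $Q$ according to $\bar Q=Q/M$. For each $\bar Q$, the sum of the $\rho_1(c_Q)$ is the scalar $\delta_1^{2g}\prod_x\kappa_1(\lambda_x)$, which does not depend on $\bar Q$. Now sum $\rho_2(c_{\bar Q})$ over $\bar Q$. The last assertion follows from (c), by induction along the derived series.

(e) The computation in (d), with $\rho_1=1$, shows that the two values of $\rho(s)$ differ by the nonzero factor $|M|^{2g}\prod_x|M|\Sw_{\lambda_x}(M)$. Now apply Lemma \ref{lem:types}.
\end{proof}

Given triples $(E,N,\rho)$ and $(E',N',\rho')$ with the same quotient $G$, their \emph{product} is $(E\times_GE',N\times N',\rho\otimes\rho')$. Its pointed lifts are pairs of pointed lifts. So its scalars $\rho(s)$ and $\kappa$ are the products of those of the factors. In particular, a product of good triples is good.

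\begin{lemma}\label{lem:ind}
Let $M\subset N$ be normal in $E$, and let $\psi_1$ be an irreducible constituent of $\rho|_M$. Let $E_1$ be its stabilizer, $N_1=N\cap E_1$, and $\rho_1$ the representation of $E_1$ on the $\psi_1$-isotypic subspace. Then $(E_1,N_1,\rho_1)$ is a triple, and
\begin{equation}\label{eq:ind}
\kappa(\lambda)=\sum_{t}\kappa_1(t\lambda t^{-1}),
\end{equation}
where $t$ runs over representatives of $N_1\backslash N$ with $t\lambda(I)t^{-1}\subset E_1$. If this triple is good, so is $(E,N,\rho)$.
\end{lemma}

\begin{proof}
Clifford theory shows that $\rho_1|_{N_1}$ is irreducible, that $E=NE_1$, and that $\delta_1=\delta$. We evaluate the scalar $\rho(s)$ on the $\psi_1$-isotypic subspace.

Group the pointed lifts according to their quotients by $M$, and apply Lemma \ref{lem:move} to the pair $(E,M)$. Only those $(\varphi,(e_x))$ for which $\varphi$ has image in $E_1$ contribute. Write $e_x=f_xt_x$, with $f_x\in E_1$ and $t_x$ one of the chosen representatives. Then $(\varphi,(f_x))$ is a pointed lift for $(E_1,N_1)$, with local homomorphisms $t_x\lambda_xt_x^{-1}$. Summing over the $t_x$ gives both claims.
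\end{proof}

\begin{lemma}\label{lem:wreath}
If $(E,N,\rho)$ is good, so is $(E\wr S_n,N^n,\rho^{\otimes n})$. Its local constant at $\lambda$ is
\begin{equation}\label{eq:wreath}
\delta^{d}\prod_i\kappa(\lambda_i).
\end{equation}
Here $d$ is the discriminant exponent of the degree $n$ algebra over $k((u))$ defined by $\lambda$, and the $\lambda_i$ are the induced local homomorphisms of its factors into $E$.
\end{lemma}

\begin{proof}
Taking traces, we may rewrite \eqref{eq:product} as a sum over unpointed lifts:
\begin{equation}\label{eq:unpointed}
\sum_Q\frac{\chi(c_Q)}{|\Aut Q|}=\delta^{2g-1}\prod_x\kappa(\lambda_x).
\end{equation}
An $E\wr S_n$-torsor is a degree $n$ cover $X'\to X$ together with an $E$-torsor on $X'$. The character of $\rho^{\otimes n}$ on the monodromy at $y$ is the product of the values of $\chi$ on the monodromies at the points of $X'$ over $y$.

Consider a component of $X'$, of genus $g_j$, with $m_j$ points over $y$. Use one of these points as the distinguished point. At each of the others, sum over all possible tame local lifts. By \eqref{eq:tame} and \eqref{eq:schur}, each such point contributes the factor
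\[
\frac1{|N|}\sum_e\chi(e)\,\frac{|N|\,\overline{\chi(e)}}{\chi(1)}=\delta,
\]
where $e$ runs over a coset of $N$. The left side of \eqref{eq:unpointed} for the wreath product is therefore
\[
\delta^{\sum_j(2g_j-2+m_j)}\prod_{x,i}\kappa(\lambda_{x,i}).
\]
The cover $X'\to X$ is tame at $y$, so by Riemann--Hurwitz the exponent is $n(2g-1)+\sum_xd_x$. This gives \eqref{eq:wreath}.

The type of $\lambda$ determines $d$ and the types of the $\lambda_i$. Indeed, the lower filtration is compatible with subgroups. Also, the tame generator of a subgroup of index $e$ in $I$ is congruent to $c^e$ modulo $I^w$, which determines its image up to conjugacy in the image of that subgroup.
\end{proof}

\subsection{Reduction to the case of cyclic wild inertia}

We first treat the case to which the others will be reduced.

\begin{prop}\label{prop:cyclic}
If $E/N$ has a normal cyclic Sylow $p$-subgroup, the triple is good.
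\end{prop}

\begin{proof}
Part (a) was proved in \S\ref{sec:normal}. For (b), fix $\lambda(c)$, of order $m$, and fix the filtration. The group $\lambda(I^w)$ is cyclic, say of order $p^n$.

Put $v^m=u$. By Artin--Schreier--Witt theory, $\lambda|_{I^w}$ is given by a unique Witt vector $(f_0,\dots,f_{n-1})$, in which each $f_i\in v^{-1}k[v^{-1}]$ has all its exponents prime to $p$. Compatibility with $\lambda(c)$ says that each $f_i$ lies in a fixed eigenspace of $\mu_m$. The upper breaks over $k((v))$ are $\max_{j\le i}p^{i-j}\deg f_j$; see \cite{OP}. So the local homomorphisms with the given invariants are parametrized by an open subset of an affine space.

Join two of them by an open subset of a line. The corresponding Katz--Gabber curves are connected and have constant genus. Hence, locally on the line and after a finite base change, they form a smooth family. It has one point over $0$ and constant tame ramification over $\infty$. By Theorem \ref{thm:sp}, the constant $\kappa$ does not vary in this family.
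\end{proof}

A finite group is \emph{$2$-hyperelementary} if it has a normal cyclic subgroup of odd order whose quotient is a $2$-group. Since $p$ is odd, such a group has a normal cyclic Sylow $p$-subgroup. The next lemma is a form of Dress induction \cite{Dress}; we include a proof. A \emph{Lagrangian} is a subspace equal to its own orthogonal.

\begin{lemma}\label{lem:dress}
Let $G$ be a finite group and $\ell$ a prime. There is a finite $G$-set $S$ with $2$-hyperelementary stabilizers such that $\ff_\ell[\mathrm{pt}\sqcup S]$, with its standard bilinear form, has a $G$-stable Lagrangian.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the Witt ring of nondegenerate $G$-invariant symmetric bilinear forms over $\ff_\ell$. A form is zero in $\mathcal W$ exactly when it has a $G$-stable Lagrangian. In particular $4=0$ in $\mathcal W$. The permutation forms give a ring homomorphism from the Burnside ring to $\mathcal W$.

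By Solomon's theorem \cite[Theorem 8.10]{Isaacs}, there is an integral combination $b$ of sets $G/H$, with $H$ $2$-hyperelementary, whose permutation character is an odd constant $m$. We claim that $m-b$ is nilpotent in $\mathcal W$.

This class is represented by a form in which every composition factor has even multiplicity. Passing to $L^\perp/L$, for an isotropic simple submodule $L$, preserves the Witt class and the parity of the multiplicity of each self-dual simple module. A form with no such $L$ is an orthogonal sum of simple modules. So $m-b$ is a sum of classes $(L,B)\perp(L,B')$ with $L$ simple.

For such a class, write $B'(\cdot,\cdot)=B(a\,\cdot,\cdot)$, where $a$ is a self-adjoint element of the field $\End_G(L)$. The square of the class is $(L\otimes L,B\otimes B)$ tensored with the form $\langle1,a_1,a_2,a_1a_2\rangle$ over $\ff_\ell[a]\otimes\ff_\ell[a]$, where $a_1=a\otimes1$ and $a_2=1\otimes a$. This algebra is a product of finite fields. Over a finite field, such a four-dimensional form has a Lagrangian. So the square is zero, which proves the claim.

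Expanding $(m-b)^n=0$ shows that $m^n=\pm1$ is an integral combination of the classes of sets $G/H$ with $H$ $2$-hyperelementary. Since $4=0$, the element $-1$ is such a combination with nonnegative coefficients.
\end{proof}

\begin{lemma}\label{lem:nonzero}
Suppose that $\rho(N)$ is abelian modulo scalars. Then every local homomorphism into $G=E/N$ has a lift $\lambda$ with $\kappa(\lambda)\ne0$.
\end{lemma}

\begin{proof}
Let $Z\subset N$ be the subgroup acting by scalars, and put $W=N/Z$. The commutator pairing on $W$ is nondegenerate, and $\End(V)$ is the direct sum of the lines $\cc\rho(w)$, for $w\in W$.

Choose any lift $\lambda$, and put $P=\lambda(I^w)$. Conjugation by $\rho(\lambda(c))$ acts on the lines with $w\in W^{\lambda(I)}$ through a character of $W^{\lambda(I)}$. Since $P$ acts coprimely, the pairing on $W^P$ is nondegenerate, and $W^P$ is the image of $C_N(P)$. We can therefore make this character trivial by multiplying $\lambda(c)$ by an element of $C_N(P)$. The result is again a lift.

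The product of the triple with its complex conjugate acts on $\End(V)$. Its constant at $(\lambda,\lambda)$ is $|\kappa(\lambda)|^2$. Apply \eqref{eq:ind} to the normal subgroup
\[
M=\{(n,n')\in N\times N: nZ=n'Z\},
\]
whose isotypic subspaces are the lines $\cc\rho(w)$. The terms of the sum correspond to the elements $w\in W^{\lambda(I)}$. By the relation in Lemma \ref{lem:ops}(b), each term is a number of pointed lifts divided by the eigenvalue of $\lambda(c)$ on the corresponding line. That eigenvalue is $1$. The number of lifts is positive, since the Katz--Gabber extension provides one. Hence $|\kappa(\lambda)|^2>0$.
\end{proof}

\begin{prop}\label{prop:heis}
Let $Z\subset N$ be the subgroup acting by scalars. If $N$ is solvable and $W=N/Z$ is an elementary abelian $\ell$-group, the triple is good.
\end{prop}

\begin{proof}
For a finite $G$-set $S$, let $E_S\subset E\wr\Sym(S)$ consist of the elements whose coordinates all have the same image $\gamma\in G$ and whose permutation is $\gamma$. This gives a triple
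\[
\cT_S=(E_S,N^S,\rho^{\otimes S})
\]
with quotient $G$. The original triple is $\cT_{\mathrm{pt}}$, and disjoint unions of $G$-sets correspond to products of triples.

Suppose that $S=G/H$, and let $E_H\subset E$ be the preimage of $H$. Choose $t_i\in E$ representing the cosets $i\in S$. Replacing each coordinate $e_i$ by $t_{\gamma i}^{-1}e_it_i$ embeds $E_S$ in $E_H\wr\Sym(S)$, compatibly with the representations. If $H$ is $2$-hyperelementary, then $\cT_S$ is good, by Proposition \ref{prop:cyclic} and Lemmas \ref{lem:wreath} and \ref{lem:ops}(a).

Now take $S$ as in Lemma \ref{lem:dress}, with Lagrangian $L$. Then $\cT_S$ is good, being a product of such triples. We show that $\cT_{\mathrm{pt}\sqcup S}$ is also good. The subspace
\[
W\otimes L\subset W\otimes\ff_\ell[\mathrm{pt}\sqcup S]
\]
is a $G$-stable Lagrangian for the commutator pairing. Its preimage $M$ in $N^{\mathrm{pt}\sqcup S}$ is thus normal in $E_{\mathrm{pt}\sqcup S}$, and it acts through distinct one-dimensional characters. Lemma \ref{lem:ind} reduces us to a one-dimensional representation, for which Lemma \ref{lem:ops}(d) applies.

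Given a datum for the original triple, use Lemma \ref{lem:nonzero} to choose local lifts $\mu_x$ into $E_S$ with $\kappa_S(\mu_x)\ne0$. The product formulas for $\cT_S$ and $\cT_{\mathrm{pt}\sqcup S}$ give
\[
\rho(s)\,\delta_S^{2g}\prod_x\kappa_S(\mu_x)=(\delta\delta_S)^{2g}\prod_x\kappa(\lambda_x)\kappa_S(\mu_x).
\]
Dividing proves (a).

For (b), let $\lambda'$ have the same type as $\lambda$, and choose $\mu$ for $\lambda$ as above. By Lemma \ref{lem:types}, there is $\mu'$ such that $(\lambda',\mu')$ has the same type as $(\lambda,\mu)$. Then $\kappa(\lambda)\kappa_S(\mu)=\kappa(\lambda')\kappa_S(\mu')$ and $\kappa_S(\mu)=\kappa_S(\mu')\ne0$. Hence $\kappa(\lambda)=\kappa(\lambda')$.
\end{proof}

The classification of finite simple groups enters only through the following fact: \emph{if $T$ is a nonabelian simple $p'$-group, then $\Out(T)$ has a central cyclic Sylow $p$-subgroup.}

Indeed, $\Out(T)$ is a $2$-group for alternating and sporadic $T$. For groups of Lie type, use the description of $\Out(T)$ in \cite[Theorem 2.5.12]{GLS}. The primes dividing the orders of diagonal and graph automorphisms divide $|T|$. So a Sylow $p$-subgroup consists of field automorphisms. It is cyclic and commutes with the field and graph automorphisms. The group of outer diagonal automorphisms is either cyclic of order dividing $n$, for $\mathrm{PSL}_n$ and $\mathrm{PSU}_n$, or has order at most $4$. In each case every prime dividing the order of its automorphism group divides $|T|$. So the Sylow $p$-subgroup centralizes it as well.

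\begin{prop}\label{prop:simple}
Let $Z=N\cap Z(E)$. If $N/Z$ is a nonabelian chief factor of $E$, the triple is good.
\end{prop}

\begin{proof}
Write $N/Z=T^n$ with $T$ simple. The preimages in $N$ of the $n$ factors commute with each other. So $V$ is a tensor product of irreducible projective representations of the factors. The group $E$ permutes these transitively, and we identify them all with a single projective representation $V_1$ of $T$.

Let $A_1\subset\Aut(T)$ be the stabilizer of $V_1$. Since $T$ is perfect, its image has trivial centralizer in $\PGL(V_1)$. Hence $V_1$ extends to a projective representation of $A_1$. Pulling back $\SL(V_1)\to\PGL(V_1)$, whose kernel is a $p'$-group, gives a triple $(E_1,N_1,\rho_1)$ with $E_1/N_1=A_1/T\subset\Out(T)$. It is good by Proposition \ref{prop:cyclic}.

Form its $n$th wreath product, and divide by the subgroup of $n$-tuples of scalars whose product is $1$. By Lemmas \ref{lem:wreath} and \ref{lem:ops}(e), we get a good triple $(E_2,N_2,\rho_2)$, in which $E_2$ is a central extension of $A_1\wr S_n$.

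Conjugation gives a map $E\to A_1\wr S_n$. Let $E_3$ be the fiber product of $E$ and $E_2$ over $A_1\wr S_n$, and let $N_3$ be the preimage of $N$. The map $E_3/Z\to E_2$ sends $N_3/Z$ isomorphically onto $N_2$. So $(E_3,N_3,\rho_2)$ is good, by Lemma \ref{lem:ops}(a),(e).

The representations $\rho$ and $\rho_2$ agree projectively on $N_3$. They therefore agree projectively on $E_3$, because $T^n$ has trivial centralizer in $\PGL(V)$. Thus they differ by a character. Lemma \ref{lem:ops}(b),(e) now shows that $(E,N,\rho)$ is good.
\end{proof}

\subsection{Proof of Theorem \ref{thm:product}(a),(b)}\label{sec:induction}

We argue by induction on $[N:Z]$, where $Z=N\cap Z(E)$. If $N=Z$, use Lemma \ref{lem:ops}(c). If $N/Z$ is a chief factor of $E$, use Proposition \ref{prop:heis} or \ref{prop:simple}. Otherwise, choose $M$ normal in $E$ with $Z\subsetneq M\subsetneq N$.

If $\rho|_M$ is not isotypic, then the triple of Lemma \ref{lem:ind} has $Z\subset N_1\subsetneq N$. It is good by induction, and so the given triple is good.

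If $\rho|_M$ is a multiple of $\psi_1$, apply Lemma \ref{lem:extend} to $(E,M,\psi_1)$. We obtain a central extension $\hat E$ of $E$, containing $M$ as a normal subgroup, and an extension $\rho_1$ of $\psi_1$ to $\hat E$. Let $\hat N$ be the preimage of $N$. Then
\[
\rho=\rho_1\otimes\rho_2,\qquad\rho_2=\Hom_M(\rho_1,\rho),
\]
and $\rho_2$ is irreducible on $\hat N/M$. The subgroup $Z\subset M$ is still central in $\hat E$, and so is the kernel of $\hat E\to E$. For the triples $(\hat E,M,\rho_1)$ and $(\hat E/M,\hat N/M,\rho_2)$, the induction parameter is therefore at most $[M:Z]$ and $[N:M]$ respectively. Both are good by induction. Lemma \ref{lem:ops}(d),(e) completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:product}(c)}\label{sec:explicit}

Let $\lambda(c)=1$ and $P=\lambda(I)$, and let $a_\lambda$ be the Artin character. Put
\[
f(\lambda)=\kappa(\lambda)/|C_N(P)|,\qquad\omega\Big(\sum n_Cu_C\Big)=\prod\omega_\psi(C)^{n_C}.
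\]
We must show that $f(\lambda)=\omega(a_\lambda)$. Both sides are nonzero, the first by Lemma \ref{lem:unit}. Note that $\chi_0(\sigma)$ in \eqref{eq:omega} is the unique rational number obtained by multiplying $\chi(\sigma)$ by a root of unity of $p$-power order.

We check the identity at each step of the proof just given. Whenever a local homomorphism has to be lifted through an extension with prime-to-$p$ kernel, we choose a lift that kills $c$.

\subsubsection*{The steps in Lemma \ref{lem:ops}}
Both $a_\lambda$ and the $u_C$ are compatible with passing to a quotient of $P$, which deals with (a). In (b), neither side changes. In (c), we have $f(\lambda)=[N:C_N(P)]\Sw_\lambda(N)$. This is the product of the numbers $\ell^{e}$, where $e$ runs over the Artin conductors of the composition factors of $N$ and $\ell$ is the characteristic of the factor. The conductor is linear in $a_\lambda$, and for $u_C$ the product is $[N:C_N(C)]=\omega_\psi(C)$. In (d), both $f$ and $\omega$ are multiplicative, because the order of a coprime centralizer is multiplicative in extensions. Part (e) follows by division.

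\subsubsection*{The step in Lemma \ref{lem:ind}}
By Glauberman's lemma \cite[Lemma 13.8, Corollary 13.9]{Isaacs}, the constituents of $\rho|_M$ fixed by $P$ form one nonempty orbit under $C_N(P)$. So we may assume that $P\subset E_1$. Then \eqref{eq:ind} reads
\[
\kappa(\lambda)=[C_N(P):C_{N_1}(P)]\,\kappa_1(\lambda),
\]
that is, $f=f_1$. In the same way, $\chi(\sigma)=[C_N(\sigma):C_{N_1}(\sigma)]\chi_1(\sigma)$ for $\sigma\in P$. Hence $\omega=\omega_1$.

\subsubsection*{The step in Lemma \ref{lem:wreath}}
Write $f^\wr$ and $\omega^\wr$ for the functions attached to the wreath product. Let the $P_i$ be the stabilizers of representatives of the orbits of $P$ on $\{1,\dots,n\}$. Formula \eqref{eq:wreath} gives $f^\wr(\lambda)=\delta^d\prod_if(\lambda_i)$.

For a combination $a$ of the $u_C$, write $a|_{P_i}=d_i\reg_{P_i}+a_i$, where $a_i$ is orthogonal to the trivial character. We claim that
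\[
\omega^\wr(a)=\prod_i\delta^{d_i}\omega(a_i).
\]
It suffices to take $a=u_C$. In that case, Mackey's formula turns the right side into $\delta^{n-o}$ times the product of the values of $\omega$ on the stabilizers in $C$ of its $o$ orbits. This equals $\omega^\wr(u_C)$, by the trace formula for $\rho^{\otimes n}$. For $a=a_\lambda$ we have $\sum d_i=d$ and $a_i=a_{\lambda_i}$ \cite[VI, \S2]{Serre}. So the identity passes to the wreath product.

\subsubsection*{The case of Proposition \ref{prop:cyclic}}
Here $P$ is cyclic. The Katz--Gabber cover therefore lifts to characteristic $0$ \cite{OW,Pop}. Comparing characters on $H^1$ shows that the lifted cover has $n_C$ branch points with inertia group $C$. By Theorem \ref{thm:sp}, we may compute $f(\lambda)$ on the lifted cover. Formula \eqref{eq:frob}, applied to $\chi_0$ and the $N$-conjugacy classes of the inertia generators, gives $f(\lambda)=\prod_C\omega_\psi(C)^{n_C}$.

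\subsubsection*{The remaining cases}
In Proposition \ref{prop:heis}, the steps above prove the identity for $\cT_S$ and $\cT_{\mathrm{pt}\sqcup S}$. Choosing $\mu$ with $\mu(c)=1$ and dividing gives it for $\cT_{\mathrm{pt}}$. Proposition \ref{prop:simple} and the induction in \S\ref{sec:induction} use only the cases and steps already checked. This completes the proof of Theorem \ref{thm:product}, and hence of Theorems \ref{thm:comparison}, \ref{thm:class} and \ref{thm:pgroup}. \qed

\end{document}
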